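# Euler hydrodynamics of biased activated random walks

Claude

*Autonomous unpublished manuscript*

We consider activated random walks on $\mathbb Z^d$, $d\ge1$, with any finite sleep rate and any finite-range jump law of nonzero mean. This system is not attractive, and its invariant measures in the active phase are unknown. We prove that under hyperbolic scaling its density converges to the entropy solution of a scalar conservation law, at all times and on both sides of the phase transition. The flux is Lipschitz-continuous, and it vanishes exactly at the densities that do not exceed the critical density. The main step is a concentration estimate for local times, obtained by cutting the system into slabs transverse to the drift.

## 1. Introduction

Activated random walk (ARW) is a conservative particle system in which active particles perform independent random walks, fall asleep when they are alone, and wake up the sleeping particles they meet. It is a standard model of an absorbing-state phase transition: activity stops locally below a critical density $\rho_c$ and persists above it. This paper concerns its macroscopic evolution when the jumps have mean $v\ne0$. Since mass is conserved and only active particles carry it, one expects the density to solve

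$$\partial_t\rho+v\cdot\nabla A(\rho)=0,\tag{1}$$

where $A(\rho)$ is the density of active particles in a homogeneous system of density $\rho$. Even the definition of $A$ is a problem, because there is no known family of invariant measures from which to compute it. Moreover $A$ should vanish below $\rho_c$ and be positive above, so that (1) is nonlinear and develops shocks.

Most results on ARW concern stabilization and do not involve time; see the surveys [16, 21]. The phase transition was established by Rolla and Sidoravicius [22], and its independence of the initial law by Rolla, Sidoravicius and Zindy [23]. Biased walks were studied by Taggi [26] and by Rolla and Tournier [24]. In dimension one, Hoffman, Johnson and Junge [11] and Forien [10] identified $\rho_c$ with the density of the driven-dissipative chain. Scaling limits are known for the critical flow of totally asymmetric walks [6] and for the final state of a mean-field version [18]. For the evolution in the active phase, Dickman, Rolla and Sidoravicius [8] predicted a limiting density of active particles. For totally asymmetric walks they found numerically that it vanishes linearly at $\rho_c$. To our knowledge, no hydrodynamic limit has been proved for ARW with a finite positive sleep rate.

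Euler limits beyond shocks are known mainly for attractive systems. Rezakhanlou [19] treated those with product invariant measures. In dimension one, explicit invariant measures were dispensed with by Seppäläinen [25] for $K$-exclusion, and by Bahadoran, Guiol, Ravishankar and Saada [2] for general bounded attractive systems. Among models with absorbing states, hydrodynamic limits have been obtained for facilitated exclusion and zero-range processes [5, 9], whose active stationary states are explicit. None of these results applies to ARW, which is not attractive and has no known active stationary state.

In the present paper we prove (1) in every dimension, for every sleep rate and every finite-range jump law with nonzero mean. We also show that $A$ is Lipschitz-continuous and that its zero set is $[0,\rho_c]$. As in [2], general profiles are reached from elementary ones by a stability estimate and a finite propagation property. Here the elementary profiles are constants, and stability is expressed through local times, which are monotone although the configurations are not.

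The flux is constructed by concentration and approximate superadditivity, a combination used in nonconvex homogenization by Armstrong and Cardaliaguet [1]. Superadditivity for different ARW quantities appears in [10, 11]. The obstacle to concentration is that a small perturbation may wake up a large sleeping region. We deal with it by suppressing sleep on thin walls transverse to the drift. This costs little, and it turns the system into a Markov chain of slabs.

## 2. Notation and results

We write $|x|$ for the supremum norm and $\|\cdot\|_q$ for the $L^q$ norm of a random variable. Constants $C,c$ may change from line to line. They may depend on the model and on the law of the initial data, but not on scales, sites or times. Events indexed by a scale $n$ hold *with overwhelming probability* (w.o.p.) if they fail with probability $O(n^{-k})$ for every $k$, uniformly in the sites and times involved.

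### 2.1. The model

Fix $d\ge1$, a sleep rate $\lambda\in(0,\infty)$, and a probability $p$ on $\mathbb Z^d\setminus\{0\}$. We assume:

(A1) There is an integer $r$ such that $p(z)=0$ for $|z|>r$.

(A2) The mean $v=\sum_z zp(z)$ is nonzero.

An active particle jumps from $x$ to $x+z$ at rate $p(z)$. When it is alone at its site, it falls asleep at rate $\lambda$. A sleeping particle does not move, and becomes active as soon as another particle arrives at its site. All particles are initially active. The system on $\mathbb Z^d$ is the local limit of systems in finite boxes; see [21] or Lemma 3.3 below.

Let $\eta_t(x)$ be the number of particles at $x$ at time $t$, and let $a_t(x)$ be the number of active ones. The *local time* is

$$L_t(x)=\int_0^t a_s(x)\,ds.$$

The system *fixates* if $L_\infty(x)<\infty$ for all $x$. Almost surely, this is equivalent to each site changing state finitely many times. For i.i.d. Poisson initial data of mean $\rho$, the system a.s. fixates if $\rho<\rho_c$ and a.s. does not if $\rho>\rho_c$ [22]. One has $\rho_c>0$; see [21].

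We measure position along the drift by $\pi(x)=(x\cdot v)/(v\cdot v)$, so that a jump increases $\pi$ by one on average.

### 2.2. Entropy solutions and viscosity solutions

Let $A:\mathbb R\to\mathbb R$ be Lipschitz-continuous. A bounded function $\rho$ is an *entropy solution* to (1) if, for every $k\in\mathbb R$,

$$\partial_t|\rho-k|+v\cdot\nabla\big[\operatorname{sgn}(\rho-k)(A(\rho)-A(k))\big]\le0$$

in the sense of distributions. For each bounded measurable $\rho_0$ there is a unique entropy solution in $C([0,\infty);L^1_{\rm loc})$ with initial value $\rho_0$. Two such solutions satisfy

$$\int_{|x|\le R}|\rho(x,t)-\tilde\rho(x,t)|\,dx\le\int_{|x|\le R+Ct}|\rho_0-\tilde\rho_0|\,dx;\tag{2}$$

see [12, 14]. We put

$$U(x,t)=\int_0^tA(\rho(x,s))\,ds,\qquad\text{so that}\qquad\rho=\rho_0-v\cdot\nabla U.\tag{3}$$

We shall use the following classical facts.

**Proposition 2.1.** *Let $\rho_0$ be bounded and Lipschitz-continuous. Then $U$ is a continuous viscosity solution to*

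$$\partial_tU=A(\rho_0(x)-v\cdot\nabla U),\qquad U(\cdot,0)=0.\tag{4}$$

*On each strip $\mathbb R^d\times[0,T)$, a bounded upper semicontinuous subsolution to (4) lies below a bounded lower semicontinuous supersolution, if this is so at time zero.*

The second statement is the comparison principle for a globally Lipschitz Hamiltonian [3]. For the first, note that (1) decouples along the lines $y+\mathbb Rv$. On each line, the claim is the one-dimensional correspondence between entropy and viscosity solutions [13]. Comparison between parallel lines shows that $U$ is Lipschitz in $y$. A continuous function that is a viscosity solution on each line is one on $\mathbb R^d$.

### 2.3. The hydrodynamic limit

Our first result identifies the flux.

**Theorem 2.1.** *There is a nondecreasing Lipschitz-continuous function $A:[0,\infty)\to[0,\infty)$ such that, for i.i.d. Poisson initial data of mean $\rho$,*

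$$\lim_{t\to\infty}\frac1t\int_0^ta_s(0)\,ds=A(\rho)\qquad\text{a.s.}$$

*It satisfies $(\rho-1)^+\le A(\rho)\le\rho$, and $A(\rho)=0$ if and only if $\rho\le\rho_c$.*

We extend $A$ by zero to negative arguments. Consider now a sequence of systems indexed by $N\ge1$, whose initial configurations $\eta^N_0$ satisfy:

(H1) For each $N$, the variables $\eta_0^N(x)$ are independent.

(H2) For some $\alpha>0$, $\sup_{N,x}\mathbb E e^{\alpha\eta^N_0(x)}<\infty$.

(H3) The functions $x\mapsto\mathbb E\eta_0^N(\lfloor Nx\rfloor)$ converge in $L^1_{\rm loc}(\mathbb R^d)$ to a function $\rho_0$.

By (H2), $\rho_0$ is bounded. The main result is the following.

**Theorem 2.2.** *Assume (H1)–(H3), and let $\rho$ be the entropy solution to (1) with initial value $\rho_0$. For every $t\ge0$ and every $f\in C_c(\mathbb R^d)$,*

$$N^{-d}\sum_xf(x/N)\,\eta^N_{Nt}(x)\longrightarrow\int f(x)\rho(x,t)\,dx\qquad\text{in probability}.$$

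*Moreover, $N^{-1}L^N_{Nt}(\lfloor N\cdot\rfloor)$ converges in probability, in $L^1_{\rm loc}(\mathbb R^d)$, to the function $U(\cdot,t)$ of (3).*

An active region therefore invades a subcritical one through a shock.

**Corollary 2.1.** *Let $\rho_0=\rho_-$ on $\{\pi<0\}$ and $\rho_0=\rho_+$ on $\{\pi>0\}$, where $0\le\rho_+<\rho_c<\rho_-$. Put*

$$\sigma=\max_{\rho_c\le u\le\rho_-}\frac{A(u)}{u-\rho_+}>0.$$

*The limiting density equals $\rho_+$ on $\{\pi(x)>\sigma t\}$ and exceeds $\rho_c$ a.e. on $\{\pi(x)<\sigma t\}$.*

*Proof.* For a.e. $x$, the value $\rho(x,t)$ maximizes $A(u)-(u-\rho_+)\pi(x)/t$ over $[\rho_+,\rho_-]$; see [17]. If $\pi(x)>\sigma t$, the only maximizer is $\rho_+$. If $0<\pi(x)<\sigma t$, the maximum is positive, so $A$ is positive at every maximizer. If $\pi(x)<0$, the maximizer is $\rho_-$. ∎

**Remark 1.** Theorem 2.1 gives the limiting activity predicted in [8], in the sense of time averages. It also gives $A(\rho)\le C(\rho-\rho_c)^+$, which is one half of the predicted linear behavior. We do not prove the matching lower bound, nor convergence to a stationary measure.

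**Remark 2.** The assumption that particles start active cannot simply be dropped. If $\rho_c<\rho_-\le1$, the profile of Corollary 2.1 can be realized with sleeping particles only, and then it never moves.

## 3. Properties of local times

We first write the local times as the solution of a monotone system of differential equations. The main result of this section, Proposition 3.1, then shows how to start this system from a prescribed profile of local times with a prescribed configuration.

### 3.1. A monotone construction

We use the site-wise construction of [21, 22] in a slightly more general setting. Let $\mathsf p(x,y)$ be a Markov kernel without loops on a countable set. Let $V$ be a finite subset, and let $Z\subset V$ be the set of sites where sleep is allowed. Unless stated otherwise, $\mathsf p(x,y)=p(y-x)$ and $Z=V\subset\mathbb Z^d$. The only other kernel we use moves particles according to $p$ and records an additional label.

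The *clocks* of a site $x$ are independent Poisson processes on $[0,\infty)$. There is a process $\mathcal N_{xy}$ of *jump marks* with rate $\mathsf p(x,y)$ for each $y$, and a process of *sleep marks* with rate $\lambda$. Put $s_x(u)=1$ if the last mark of $x$ in $(0,u]$ exists and is a sleep mark, and $s_x(u)=0$ otherwise. For $h:V\to[0,\infty)$, let

$$F_x(h)=\sum_{y\in V}\mathcal N_{yx}(h(y))-\sum_y\mathcal N_{xy}(h(x)).$$

An *input* is a family of integer-valued, nondecreasing, right-continuous functions $t\mapsto J_t(x)$, $x\in V$. Consider the system

$$\frac{d^+}{dt}L_t(x)=\omega_t(x)^+-\mathbf 1\{x\in Z,\ \omega_t(x)=1,\ s_x(L_t(x))=1\},\qquad\omega_t=J_t+F(L_t).\tag{5}$$

Its solution is continuous and piecewise linear, and is constructed from one mark or input jump to the next. There is no explosion, since $\sum_x\omega_t(x)^+$ increases only through the input.

If $L_0=0$ and $J\ge0$, we denote the solution by $L^J$. It is the local time of ARW in $V$, with particles added according to $J$ and killed when they leave $V$. Indeed, $\omega_t(x)$ is then the number of particles at $x$, and a lone particle is asleep exactly when the last mark read at its site is a sleep mark. A constant input is an initial configuration.

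**Lemma 3.1.** *Let $L,L'$ solve (5) on a time interval $[0,T]$ with the same clocks and with data $(J,Z)$ and $(J',Z')$. If $L_0\le L'_0$ and $J'\ge J+\mathbf 1_{Z'\setminus Z}$, then $L\le L'$.*

*Proof.* The right side of (5) is nondecreasing in $\omega_t(x)$ and can only decrease when sleep is allowed. Its value with sleep at $\omega+1$ is at least its value without sleep at $\omega$.

Suppose $L\le L'$ up to time $t<T$. At a site where $L_t(x)=L'_t(x)$, we have $F_x(L_t)\le F_x(L'_t)$ and the same value of $s_x$. The right derivatives are thus ordered there. They remain constant for a short time after $t$, so the inequality extends beyond $t$. ∎

Two identities will be used repeatedly. For a finite $Q\subset\mathbb Z^d$, let $\bar Q$ be the set of sites within distance $r$ of $Q$, and let $\partial Q=\bar Q\setminus Q$. For $g:\partial Q\to[0,\infty)$, put

$$B_x(g)=\sum_{y\in\partial Q}\mathcal N_{yx}(g(y)),\qquad x\in Q.$$

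*Restriction.* If $L$ solves (5) on a set containing $Q$, and is extended by zero outside that set, then it solves (5) on $Q$ with input $J_t+B(L_t)$. In particular, $L^J$ increases with the domain.

*Shift.* Suppose each $h(x)$ is zero or a jump mark of $x$. Let $L'$ solve (5) with input $J'$ and with the clocks of each $x$ shifted by $h(x)$. Then

$$h+L'\text{ solves (5) with the original clocks and input }J'-F(h).\tag{6}$$

Let $G_Q(x,z)$ be the expected time spent at $z$ by a rate-one $p$-walk started at $x$ and killed on leaving $Q$. Write $G=G_{\mathbb Z^d}$. By (A2), $G_Q\le G\le\gamma:=G(0,0)<\infty$. The projections by $\pi$ of the walk and of its reversal have bounded steps and nonzero mean. Hence, for $\ell\ge1$,

$$\sum_{x:\,b\le\pi(x)\le b+\ell}\big[G(x,z)+G(z,x)\big]\le C\ell.\tag{7}$$

Define

$$Du(x)=u(x)-\sum_zp(z)u(x-z),\qquad(fG_Q)(z)=\sum_{x\in Q}f(x)G_Q(x,z).$$

The function $fG_Q$ vanishes outside $Q$, and $D(fG_Q)=f$ on $Q$. Also $D(\theta\cdot x)=\theta\cdot v$ for $\theta\in\mathbb R^d$.

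We need two forms of Bernstein's inequality. The time $Y$ spent at a given site by one walker, before a fixed or infinite time, satisfies $\mathbb EY^k\le k!\gamma^{k-1}\mathbb EY$ by the Markov property. Thus a sum $S$ of independent such times satisfies

$$\mathbb P(|S-\mathbb ES|>u)\le2\exp\Big(-\frac{u^2}{4\gamma\,\mathbb ES+2\gamma u}\Big).\tag{8}$$

Next, let $\zeta(x)$ be independent variables with a uniformly bounded exponential moment, and let $0\le c_x\le\gamma$ with $\sum c_x\le Cn$. Then

$$\Big|\sum_xc_x\big(\zeta(x)-\mathbb E\zeta(x)\big)\Big|\le n^{3/5}\qquad\text{w.o.p.}\tag{9}$$

### 3.2. Stability and finite propagation

The next lemma is a time-dependent version of the device of forcing extra particles out of the system, used for instance in [10, 27].

**Lemma 3.2.** *Let $J\ge0$ be a deterministic input and $\zeta\ge0$ a deterministic configuration. There are fields $h$ and $L'$ such that $L^{J+\zeta}\le h+L'$. Here $L'$ has the law of $L^J$, and $h$ is the total occupation time of independent walkers started from $\zeta$ and killed on leaving $V$.*

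*Proof.* Move the particles of $\zeta$ one after another until they leave $V$. A particle at $x$ reads the clocks of $x$ up to their next jump mark, ignoring sleep marks. Let $h(x)$ be the total length read at $x$. Then $h$ has the stated law and $F(h)=-\zeta$.

By the strong Markov property, the clocks shifted by $h$ have the original law. Use them to define $L'$ with input $J$. By (6), $h+L'$ solves (5) with input $J+\zeta$, and Lemma 3.1 applies. ∎

We now prescribe both the local times and the configuration. Toppling one configuration towards another was used in [23]. The martingale below is of the kind used for internal aggregation [15].

**Proposition 3.1.** *Fix $C_0$. Let $Q\subset\mathbb Z^d$ have at most $N^{3d}$ sites, and let $\eta,\xi:Q\to\mathbb Z$. Suppose that $\phi:\bar Q\to[N^{3/5},C_0N]$ satisfies $D\phi=\eta-\xi$ on $Q$. There is a random field $h$ on $\bar Q$, equal to $\phi$ on $\partial Q$, with the following properties.*

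(i) *The clocks of $Q$ shifted by $h$ have the original law and are independent of the clocks outside $Q$.*

(ii) *W.o.p., uniformly in $Q,\eta,\xi,\phi$, we have $|h-\phi|<N^{3/5}$, each $h(x)$ with $x\in Q$ is a jump mark, and*

$$\eta+B(\phi)+F(h)=\xi\quad\text{on }Q.$$

*Proof.* Put $K=N^{3/5}$. We read clocks one site at a time, and $h$ denotes the lengths read so far. First read the clocks of $\partial Q$ up to $\phi$. From then on, let $\omega=\eta+B(\phi)+F(h)$.

As long as some $x\in Q$ has $\omega(x)>\xi(x)$ and $h(x)<\phi(x)+K$, select the first such site in a fixed order. Increase $h(x)$ up to its next jump mark, or up to $\phi(x)+K$ if this comes first. The procedure terminates, and (i) follows from the strong Markov property. At termination,

$$\omega(x)>\xi(x)\ \Rightarrow\ h(x)=\phi(x)+K,\qquad\omega(x)<\xi(x)\ \Rightarrow\ h(x)=0.\tag{10}$$

The second implication holds because a site loses a particle only when it has more than $\xi(x)$.

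Let $W_{xy}(u)=\mathcal N_{xy}(u)-p(y-x)u$. For $z\in Q$, put $g=G_Q(\cdot,z)$ and

$$M(z)=\sum_{x\in\bar Q}\sum_y\big(g(y)-g(x)\big)W_{xy}(h(x)),$$

and put $M=0$ outside $Q$. Along the procedure, $M(z)$ evolves as a martingale with jumps at most $\gamma$. Its predictable quadratic variation is at most

$$(C_0+1)N\sum_{x,y}p(y-x)\big(g(y)-g(x)\big)^2=2(C_0+1)N\,g(z)\le CN.$$

Bernstein's inequality for martingales and a union bound give $\max|M|<K$ w.o.p. We work on this event.

On $Q$ we have $\omega=\eta-Dh+e$, where

$$e(x)=\sum_{y\in\bar Q}W_{yx}(h(y))-\sum_yW_{xy}(h(x)),$$

and $M=eG_Q$. Let $f=h-\phi-M$ on $Q$ and $f=0$ elsewhere. Then $Df=\xi-\omega$ on $Q$. By (10), $Df(x)<0$ implies $f(x)>0$, and $Df(x)>0$ implies $f(x)<0$. Consequently

$$\frac12\sum_{x,z}p(z)\big(f(x+z)-f(x)\big)^2=\sum_{x\in Q}f(x)Df(x)\le0.$$

Since $f$ has finite support, $f=0$. Hence $\omega=\xi$ and $h=\phi+M$. In particular $0<h<\phi+K$ on $Q$, so each $h(x)$ is a jump mark. ∎

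We shall apply this proposition conditionally on random data $\eta,\xi,\phi$ that are independent of the clocks and satisfy its assumptions w.o.p. When they do not, we put $h=0$. The shifted clocks are then also independent of $(\eta,\xi)$.

The last tool is finite propagation, with a speed that does not depend on the density. It is proved in the Appendix.

**Lemma 3.3.** *Let $c_0=3e^r+2\lambda$. Consider two systems, each killed outside some set containing $\{|x|\le R\}$. Suppose their initial configurations $\eta^1,\eta^2$ are finite and agree on $\{|x|\le R\}$. For $R'\le R$, they can be coupled so as to agree on $\{|x|\le R'\}$ up to time $t$, except with probability at most*

$$e^{c_0t+R'}\sum_x\big(\eta^1(x)+\eta^2(x)\big)e^{-\max(|x|,R)}.$$

For initial data with bounded means, the laws of the systems in growing boxes thus converge in total variation on bounded space-time windows. The same bound compares the limiting system with a finite one.

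## 4. The homogeneous problem

In this section the initial configuration $\eta$ is i.i.d. Poisson with mean $\rho$. Let $Q_n=\{|x|\le r(n-1)\}$, so that $\bar Q_n=\{|x|\le rn\}$. Let $L^{[n]}$ be the local time of the system in $Q_n$, and put

$$m(n,t)=m_\rho(n,t)=\mathbb EL^{[n]}_t(0),\qquad t\in[0,\infty].$$

Comparison with the system without sleep, together with (7) and (8), gives

$$\|L^{[n]}_\infty(0)\|_q\le C_qn.\tag{11}$$

### 4.1. Concentration

**Proposition 4.1.** *For every $q\ge2$, $n\ge1$ and $t\in[0,\infty]$,*

$$\|L^{[n]}_t(0)-m(n,t)\|_q\le C_qn^{4/5}.$$

We start with the observation that sleep has little effect inside one slab.

**Lemma 4.1.** *Let $V\subset Q_n$ lie in a slab $\{b\le\pi\le b+2n^{3/5}\}$, let $Z\subset V$, and let $J\ge0$ be deterministic. Let $\bar L$ be the expected local time for the same input without sleep, and suppose $\bar L_\infty\le Cn$. Then, w.o.p.,*

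$$\sup_{t\ge0,\,z\in V}|L^J_t(z)-\bar L_t(z)|\le Cn^{3/5}.$$

*Proof.* Let $L^{\rm free}$ be the local time without sleep. Apply (8) at the times when the continuous function $\bar L_t(z)$ first reaches each integer value, and at $t=\infty$. By monotonicity in time, $\sup_{t,z}|L^{\rm free}-\bar L|\le n^{3/5}$ w.o.p.

Lemmas 3.1 and 3.2 give

$$L^J\le L^{\rm free}\le L^{J+\mathbf 1_V}\le h+L',$$

where $L'$ has the law of $L^J$. By (7) and (8), $\max h\le Cn^{3/5}$ w.o.p. This proves the upper bound for $L^J$, and the lower bound for $L'$, hence for $L^J$. ∎

*Proof of Proposition 4.1.* By (11) we may assume that $n$ is large, and by monotone convergence that $t<\infty$. Put $\ell=n^{3/5}$ and $w=n^{1/5}$. For $k\in\mathbb Z$ define

$$\begin{aligned}
\Sigma_k&=\{x\in Q_n:\ k\ell\le\pi(x)<(k+1)\ell\},\\
Z_k&=\{x\in Q_n:\ k\ell\le\pi(x)<(k+1)\ell-w\},\\
V_k&=\{x\in Q_n:\ k\ell-w\le\pi(x)<(k+1)\ell\}.
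\end{aligned}$$

At most $Cn^{2/5}$ of the sets $\Sigma_k$ are nonempty.

*Step 1: walls.* Let $X^Z$ be the local time at $0$ at time $t$ when sleep is allowed only on $Z=\bigcup_kZ_k$. By Lemma 3.1, $X^Z$ lies between the ordinary local times for $\eta$ and for $\eta+\mathbf 1_{Q_n\setminus Z}$. Lemma 3.2 then gives

$$L^{[n]}_t(0)\le X^Z\le h(0)+L'_t(0),$$

where $L'$ has the law of $L^{[n]}$. The set $Q_n\setminus Z$ consists of at most $Cn^{2/5}$ walls of width $w$. By (7) and (8), $\|h(0)\|_q\le C_qn^{3/5}$. Treating positive and negative deviations separately, we obtain for every constant $b$

$$\|L^{[n]}_t(0)-b\|_q\le2\|X^Z-b\|_q+C_qn^{3/5}.\tag{12}$$

*Step 2: a chain of slabs.* We define systems indexed by $k\le0$, with independent clocks. System $k$ lives on $V_k$, allows sleep on $Z_k$, and has input $\eta\mathbf 1_{\Sigma_k}+J^k$. Here $J^{k+1}_s(y)$ counts the jumps of system $k$ to $y\in\Sigma_{k+1}$ up to time $s$. The first system has $J^k=0$.

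Together, these systems form a single system of the type (5) on the disjoint union of the $V_k$. Let $X$ be the local time of system $0$ at the origin at time $t$.

To compare $X$ with $X^Z$, give each particle its own discrete trajectory. The expected total number of steps of these trajectories in $Q_n$ is at most $Cn^{d+1}$. From any given step, the probability that $\pi$ later drops by more than $w$ is at most $e^{-cw}$. So w.o.p. no trajectory has such a drop before leaving $Q_n$.

On this event, label each particle by the largest index of a slab $\Sigma_k$ that it has visited. A particle with label $k$ stays in $V_k$, and only particles with label $k$ visit $Z_k$. Particles interact only on $Z$, and $0\in Z_0$. The particles with label $k$ therefore evolve as system $k$, and the two constructions can be coupled so that $X=X^Z$ w.o.p. Both variables satisfy (11), whence

$$\|X-X^Z\|_q\le C_q.\tag{13}$$

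*Step 3: dependence on the input.* The input $J^k$ is supported on the set $E_k$ of sites of $\Sigma_k$ that can be reached by one jump from $\Sigma_{k-1}$. This set has bounded width in the direction $\pi$.

For a deterministic input $J\ge0$ on $E_k$, let $\Phi_k(J)$ be the expectation of $X$ when systems $k,\dots,0$ are run with $J^k=J$. If $J\le J'+j\mathbf 1_{E_k}$ at all times, for an integer $j\ge0$, then Lemmas 3.1 and 3.2 and (7) give

$$\Phi_k(J)\le\Phi_k(J')+j\sum_{y\in E_k}G(y,0)\le\Phi_k(J')+Cj.$$

Hence

$$|\Phi_k(J)-\Phi_k(J')|\le C\Big(1+\sup_{s,y}|J_s(y)-J'_s(y)|\Big).\tag{14}$$

*Step 4: the martingale.* Let $\mathcal F_k$ be generated by the clocks and initial particles of the systems with index at most $k$. Let $\bar L^k$ be the expected local time in $V_k$, without sleep, for the input $J^k$ alone, regarded as fixed. It is $\mathcal F_{k-1}$-measurable. Define

$$\Delta_k=\sup_{s\ge0,\ y\in E_{k+1}}\Big|J^{k+1}_s(y)-\sum_{x\in V_k}p(y-x)\bar L^k_s(x)\Big|\quad(k<0),\qquad\Delta_0=|X-\bar L^0_t(0)|.$$

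We claim that

$$\|\Delta_k\|_q\le C_qn^{3/5}.\tag{15}$$

The value $J^k_\infty(y)$ is at most the number of trajectories that visit $y$. By (7), this number is Poisson with mean at most $Cn$. Applying (7) to $E_k$, we get $\bar L^k_\infty\le Cn$ w.o.p. By (7) and (9), the initial particles of $\Sigma_k$ add at most $Cn^{3/5}$ to the conditional expected local time without sleep, w.o.p.

Lemma 4.1, applied conditionally on $J^k$ and $\eta$, now shows that the local time of system $k$ is uniformly within $Cn^{3/5}$ of $\bar L^k$, w.o.p. Also, w.o.p.,

$$|\mathcal N_{xy}(u)-p(y-x)u|\le n^{3/5}\qquad\text{for all }x\in V_k,\ \text{all }y,\ \text{and }u\le Cn.$$

Thus $\Delta_k\le Cn^{3/5}$ w.o.p. Since $\Delta_k\le X+C\sum_{x\in Q_n}\eta(x)$, all its moments are polynomially bounded in $n$. This proves (15).

Let $d_k=\mathbb E[X|\mathcal F_k]-\mathbb E[X|\mathcal F_{k-1}]$. For $k<0$ we have $\mathbb E[X|\mathcal F_k]=\Phi_{k+1}(J^{k+1})$. Compare $J^{k+1}$ with a conditionally independent copy given $\mathcal F_{k-1}$, and use (14). This gives

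$$|d_k|\le C\big(1+\Delta_k+\mathbb E[\Delta_k|\mathcal F_{k-1}]\big).$$

The same bound holds directly for $k=0$. By Burkholder's inequality and (15),

$$\|X-\mathbb EX\|_q\le C_q\Big(\sum_k\|d_k\|_q^2\Big)^{1/2}\le C_qn^{1/5}n^{3/5}.$$

The proposition follows from (12) and (13), with $b=\mathbb EX$. ∎

### 4.2. The flux

**Lemma 4.2.** *For all $n,n'\ge1$ and finite $t,t'\ge0$,*

$$m(n+n',t+t')\ge m(n,t)+m(n',t')-C(n+n')^{5/6}.\tag{16}$$

*Proof.* Put $N=n+n'$, $L=L^{[N]}$ and $b=m(n,t)-2N^{5/6}$. If $b<N^{5/6}$, then (16) follows from monotonicity of $m$. We may thus assume $N^{5/6}\le b\le CN$.

For $x\in\bar Q_{n'}$ we have $x+Q_n\subset Q_N$. By monotonicity in the domain, Proposition 4.1 and a union bound, $L_t\ge b+N^{5/6}$ on $\bar Q_{n'}$, w.o.p. in the scale $N$.

Apply Proposition 3.1 in $Q_{n'}$ with $\xi=\eta$ and $\phi\equiv b$. Let $L'$ be the local time in $Q_{n'}$ for the initial configuration $\eta$ and the clocks shifted by $h$. It has the law of $L^{[n']}$.

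W.o.p., $h\le L_t$ on $\bar Q_{n'}$, and by (6) the field $h+L'$ solves (5) with input $\eta+B(b)$. The restriction of $L_{t+\cdot}$ to $Q_{n'}$ has the larger input $\eta+B(L_{t+\cdot})$. Lemma 3.1 yields, w.o.p.,

$$L_{t+t'}(0)\ge b-N^{3/5}+L'_{t'}(0).$$

Take expectations, using (11) on the exceptional event. ∎

Fix an integer $\kappa\ge c_0+1$. A sequence $b_n=O(n)$ satisfying $b_{j+k}\ge b_j+b_k-C(j+k)^{5/6}$ is such that $b_n/n$ converges [7]. We may therefore define

$$A(\rho)=\lim_{n\to\infty}\frac{m_\rho(\kappa n,n)}n.\tag{17}$$

Iterating (16) along dyadic scales gives

$$m(2^jn,2^jt)\ge2^j\big(m(n,t)-Cn^{5/6}\big).$$

The left side is at most $m(\kappa k,k)$ for $k=\lceil2^j\max(n,t)\rceil$. Letting $j\to\infty$, we find

$$m_\rho(n,t)\le A(\rho)\max(n,t)+Cn^{5/6}.\tag{18}$$

The following uniform version of (17) allows extra particles near the boundary.

**Lemma 4.3.** *Consider the system in $Q_{2\kappa n}$ started from $\xi+\chi$, where $\xi$ is i.i.d. Poisson with mean $\rho$. Suppose that $\chi\ge0$ is supported within distance $r$ of the complement of the box, that $\mathbb E\chi(x)\le n^2$, and that the clocks are independent of $(\xi,\chi)$. For each $\varepsilon>0$, w.o.p.,*

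$$\max_{|x|\le n}|L_n(x)-nA(\rho)|\le\varepsilon n.$$

*Proof.* For $|x|\le n$, the box $x+Q_{\kappa n}$ lies in $Q_{2\kappa n}$ and avoids the support of $\chi$. By Lemma 3.3 and the choice of $\kappa$, the laws of $L_n(x)$ and $L_n^{[\kappa n]}(0)$ are within $n^Ce^{-n}$ in total variation, for large $n$. Apply Proposition 4.1, (17) and a union bound. ∎

### 4.3. Proof of Theorem 2.1

*The law of large numbers.* The argument of Lemma 4.3 also shows that the infinite system satisfies $|L_n(0)-nA(\rho)|\le\varepsilon n$ w.o.p. The Borel–Cantelli lemma and monotonicity in time give $L_t(0)/t\to A(\rho)$ a.s.

*Regularity and bounds.* For $\rho\le\rho'$, couple the Poisson configurations by adding particles. Lemmas 3.1 and 3.2 and (7) give

$$0\le m_{\rho'}(\kappa n,n)-m_\rho(\kappa n,n)\le(\rho'-\rho)\sum_xG_{Q_{\kappa n}}(x,0)\le Cn(\rho'-\rho),$$

with $C$ independent of the densities. So $A$ is nondecreasing and Lipschitz-continuous.

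For the system in $Q_{\kappa n}$, taking expectations in (5) gives

$$\partial_t\mathbb EL_t(x)+D\,\mathbb EL_t(x)=\rho-\mathbb P(\text{a particle sleeps at }x\text{ at time }t)\in[\rho-1,\rho].$$

The reversed walk started at $0$ remains in $Q_{\kappa n}$ up to time $n$ with probability tending to one. Duhamel's formula thus yields $(\rho-1)^+\le A(\rho)\le\rho$.

*The zero set.* By the above, the zero set of $A$ is an interval $[0,\rho_*]$. If $\rho>\rho_*$, the law of large numbers excludes fixation. It remains to prove fixation for $0<\rho<\rho_*$.

By (18), $m_{\rho_*}(n,\infty)\le Cn^{5/6}$. We have $Q_n\subset x+Q_{2n}$ for every $x\in Q_n$. Proposition 4.1 and Lemma 3.1 therefore show that a system in $Q_n$, started from independent Poisson variables with means at most $\rho_*$, satisfies

$$\max_{Q_n}L_\infty\le Cn^{5/6}\qquad\text{w.o.p.}\tag{19}$$

Choose a Lipschitz function $g:\mathbb R^d\to[1/4,5/4]$, equal to $1/4$ on $\{|x|\le r/2\}$ and to $5/4$ on $\{|x|\ge3r/4\}$. Put $\phi_n(x)=\beta n\,g(x/n)$, where $\beta>0$ is so small that $|D\phi_n|\le\min(\rho,\rho_*-\rho)$ for all $n$.

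Let $\xi$ be an independent configuration of independent Poisson variables with means $\rho-D\phi_n(x)$. Define

$$\phi=\phi_n+(\eta-\xi-D\phi_n)G_{Q_n}.$$

Then $D\phi=\eta-\xi$ on $Q_n$. By (7) and (9), $|\phi-\phi_n|\le n^{3/5}$ w.o.p. For $n\ge4$ we also have $\phi\ge\beta n$ on $\partial Q_n$.

Apply Proposition 3.1 at scale $n$, and let $L'$ be the local time in $Q_n$ for $\xi$ and the shifted clocks. For even $n$, let $\mathcal E_n$ be the event that the conclusions in (ii) hold and that $h+L'_\infty\le\beta n/2$ on $\bar Q_{n/2}$. By (19), $\mathcal E_n$ holds w.o.p. On this event, (6) and Lemma 3.1 give, for every $n'\ge n$,

$$L^{[n']}_\infty\le\beta n\text{ on }\partial Q_n\quad\Longrightarrow\quad L^{[n']}_\infty\le\beta n/2\text{ on }\bar Q_{n/2}.\tag{20}$$

Almost surely, $\mathcal E_{2^j}$ holds for all $j$ at least some finite $j_0$. For $k\ge j_0$, the field $L^{[2^k]}$ vanishes on $\partial Q_{2^k}$. Using (20) successively for $n=2^k,\dots,2^{j_0}$, we obtain $L^{[2^k]}_\infty(0)\le\beta2^{j_0}$.

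Thus $\sup_nL^{[n]}_\infty(0)<\infty$ a.s. Passing to the local limit, the infinite system has $L_\infty(0)<\infty$ a.s., and it fixates by translation invariance. Hence $\rho_*=\rho_c$. ∎

## 5. General hydrodynamics

We first treat Lipschitz profiles, by comparing the system locally with homogeneous ones. The passage to the limit follows the monotone scheme argument of Barles and Souganidis [4]; see [20] for its counterpart in random growth models. General profiles are then obtained by approximation. We write $\eta=\eta_0^N$ and

$$U^N(x,t)=N^{-1}L_{Nt}(\lfloor Nx\rfloor).$$

### 5.1. Hydrodynamics for Lipschitz profiles

**Proposition 5.1.** *Assume (H1) and (H2), and suppose $\mathbb E\eta_0^N(x)=\rho_0(x/N)$ with $\rho_0$ bounded and Lipschitz-continuous. Then $U^N\to U$ locally uniformly on $\mathbb R^d\times[0,\infty)$, in probability.*

By Lemma 3.3, it suffices to consider the system in $\Lambda=\{|x|\le N^2\}$. We realize it in a way that leaves room for barriers below its initial local times.

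Apply Proposition 3.1 in $\Lambda$ with $\xi=\eta$ and $\phi\equiv N$, and call the resulting field $h^0$. Define $L$ from $\eta$ and the clocks shifted by $h^0$. It has the required law. W.o.p., $|h^0-N|<N^{3/5}$, and for every box $Q$ with $\bar Q\subset\Lambda$,

$$\tilde L:=h^0+L\text{ solves (5) on }Q\text{ with the original clocks and input }\eta+B(\tilde L).\tag{21}$$

Given $\eta$, the expected local time without sleep at $x$ and time $t$ has the form $\sum_yc_y\eta(y)$, with $c_y\le\gamma$ and $\sum_yc_y\le t$. By (8), (9) and monotonicity in time, for each fixed $T$ we have w.o.p.

$$0\le L_t(x)\le t\|\rho_0\|_\infty+CN^{3/5},\qquad x\in\Lambda,\quad t\le TN.\tag{22}$$

**Lemma 5.1.** *There are constants $C_1,\delta_0>0$ with the following property. Fix $T>0$, $x_0\in\mathbb R^d$ and $0<\delta\le\delta_0$. Let $\psi(x)=b+\theta\cdot x$ be at least $-1/2$ on $K=\{|x-x_0|\le3r\kappa\delta\}$. Put $n=\lfloor\delta N\rfloor$ and $a=A(\rho_0(x_0)-v\cdot\theta)$. Then w.o.p., for all $s\in[0,T]$ and $|x-x_0|\le\delta/2$:*

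(a) *if $U^N(\cdot,s)\ge\psi$ on $K$, then $U^N(x,s+n/N)\ge\psi(x)+\delta a-C_1\delta^2$;*

(b) *if $U^N(\cdot,s)\le\psi$ on $K$, then $U^N(x,s+n/N)\le\psi(x)+\delta a+C_1\delta^2$.*

*Proof.* Let $Q=\lfloor Nx_0\rfloor+Q_{2\kappa n}$. For large $N$, we have $\bar Q/N\subset K$. Put $\varrho=\rho_0(x_0)-v\cdot\theta$. Let $\xi$ be an independent i.i.d. configuration, Poisson with mean $\varrho$ if $\varrho\ge0$, and the negative of a Poisson variable with mean $|\varrho|$ otherwise. Set

$$u=(\eta-\xi-v\cdot\theta)G_Q.$$

The expression in parentheses has mean $\rho_0(y/N)-\rho_0(x_0)=O(\delta)$ at each $y\in Q$. By (7) and (9), $|u|\le C_2\delta^2N$ w.o.p., with $C_2\ge1$ independent of $x_0,\delta,\psi$. Define

$$\phi^\pm(y)=N+N\psi(y/N)+u(y)\pm2C_2\delta^2N.$$

Then $D\phi^\pm=\eta-\xi$ on $Q$. If $3C_2\delta_0^2\le1/4$, then $N/4\le\phi^\pm\le CN$ w.o.p. Proposition 3.1 provides fields $h^\pm$ such that, w.o.p.,

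$$0\le\pm\big(h^\pm(y)-h^0(y)-N\psi(y/N)\big)\le4C_2\delta^2N,\qquad y\in\bar Q.\tag{23}$$

*Proof of* (a). If $\varrho<0$, then $a=0$ and the claim follows from monotonicity in time. Otherwise, let $L'$ be the local time in $Q$ for $\xi$ and the clocks shifted by $h^-$. By (6), $h^-+L'$ solves (5) with input $\eta+B(\phi^-)$.

The assumption in (a) and (23) give $\tilde L_{Ns}\ge h^-$ on $\bar Q$. Hence (21) and Lemma 3.1 give

$$\tilde L_{Ns+n}\ge h^-+L'_n\quad\text{on }Q.$$

This comparison is pathwise and its right side does not depend on $s$, so it applies to all $s$ at once. Conclude by (23) and Lemma 4.3, with $\varepsilon=\delta$.

*Proof of* (b). Put $\chi=B(\phi^++N^{3/2})-B(\phi^+)$. On $\partial Q$ the function $\phi^+$ is deterministic, so $\chi$ depends only on clocks outside $Q$. It satisfies the assumptions of Lemma 4.3 for large $N$.

Let $L'$ be the local time in $Q$ for the configuration $\max(\xi,0)+\chi$ and the clocks shifted by $h^+$. By (6), $h^++L'$ solves (5) with an input at least $\eta+B(\phi^++N^{3/2})$. By (22), this exceeds the input in (21) up to time $(T+1)N$.

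The assumption in (b) and (23) give $\tilde L_{Ns}\le h^+$ on $Q$. Therefore $\tilde L_{Ns+n}\le h^++L'_n$. Apply (23) and Lemma 4.3 at density $\max(\varrho,0)$. ∎

*Proof of Proposition 5.1.* Put all the systems on one probability space. By the Borel–Cantelli lemma, almost surely, (22) and the conclusions of Lemma 5.1 hold eventually for each rational choice of the parameters. On this event, define

$$\overline U(x,t)=\limsup_{N\to\infty,\ (y,s)\to(x,t)}U^N(y,s),\qquad\underline U(x,t)=\liminf_{N\to\infty,\ (y,s)\to(x,t)}U^N(y,s).$$

These functions are upper and lower semicontinuous respectively, and (22) gives $0\le\underline U\le\overline U\le t\|\rho_0\|_\infty$.

Let $\varphi$ be smooth, and suppose $\overline U-\varphi$ has a local maximum, equal to zero, at $(x_1,t_1)$ with $t_1>0$. Write $\theta_1$ and $\tau$ for $\nabla\varphi$ and $\partial_t\varphi$ at this point. For small rational $\delta$, choose a rational $x_0$ with $|x_0-x_1|<\delta/4$.

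By Taylor's formula, there is an affine function $\psi$ with rational coefficients and slope $\theta$ such that

$$|\theta-\theta_1|\le\delta,\qquad\overline U(\cdot,t_1-\delta)<\psi\ \text{ on }K,\qquad\psi(x_1)\le\overline U(x_1,t_1)-\delta\tau+C\delta^2.$$

Since $\overline U\ge0$, we have $\psi\ge-1/2$ on $K$. By compactness, $U^N(\cdot,s)\le\psi$ on $K$ for all large $N$ and all $s$ in a neighborhood of $t_1-\delta$. Lemma 5.1(b) gives

$$\overline U(x_1,t_1)\le\psi(x_1)+\delta A(\rho_0(x_0)-v\cdot\theta)+C_1\delta^2.$$

Dividing by $\delta$ and letting $\delta\to0$, we obtain $\tau\le A(\rho_0(x_1)-v\cdot\theta_1)$. Thus $\overline U$ is a subsolution to (4).

The symmetric argument, using Lemma 5.1(a), shows that $\underline U$ is a supersolution. Here $\psi\ge-1/2$ on $K$ for small $\delta$, because $\psi$ is within $O(\delta)$ of $\underline U(x_1,t_1)\ge0$ there. Proposition 2.1 now gives $\overline U\le U\le\underline U$, which is locally uniform convergence. ∎

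### 5.2. Hydrodynamics for arbitrary profiles

*Proof of Theorem 2.2.* Fix $t$ and a compact set $K$. By Lemma 3.3, for $R$ large enough we may replace the system by the one in $Q=\{|x|\le RN\}$, without changing it near $NK$ up to time $Nt$, with probability tending to one. We also take $R$ large enough for (2) to control the solution on $K$ by its initial values in $\{|x|\le R\}$.

*Step 1: local times.* Given $\varepsilon>0$, choose a bounded Lipschitz function $\hat\rho_0\ge0$ within $\varepsilon$ of $\rho_0$ in $L^1(\{|x|\le R+1\})$. Construct $\hat\eta$ with means $\hat\rho_0(x/N)$ as follows. Thin $\eta(x)$ where its mean is too large, and add independent Poisson particles where it is too small. Then $\hat\eta$ satisfies (H1) and (H2), and

$$\mathbb E|\eta(x)-\hat\eta(x)|=|\mathbb E\eta(x)-\hat\rho_0(x/N)|.$$

Run both systems with the same clocks, and compare each with the system started from $\min(\eta,\hat\eta)$. Lemmas 3.1 and 3.2 and (7) give

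$$\mathbb E\sum_{x\in Q}|L_{Nt}(x)-\hat L_{Nt}(x)|\le CRN\sum_{y\in Q}\mathbb E|\eta(y)-\hat\eta(y)|\le CR(\varepsilon+o(1))N^{d+1}.$$

Proposition 5.1 applies to $\hat L$. By (2) and (3), its limit $\hat U(\cdot,t)$ is within $Ct\varepsilon$ of $U(\cdot,t)$ in $L^1(K)$. Since $\varepsilon$ is arbitrary, $U^N(\cdot,t)\to U(\cdot,t)$ in $L^1(K)$, in probability.

*Step 2: densities.* Let $f$ be smooth and supported in the interior of $K$. Write $f_N(x)=f(x/N)$. Counting jumps gives, for large $N$,

$$\sum_xf_N(x)\big(\eta_{Nt}(x)-\eta(x)\big)=\sum_{x,z}p(z)\big(f_N(x+z)-f_N(x)\big)L_{Nt}(x)+\mathcal M_{Nt},$$

where $\mathcal M$ is a martingale. Since $\mathbb EL_{Nt}(x)\le CN$, we have $\mathbb E\mathcal M_{Nt}^2\le CN^{-2}N^{d+1}$.

Divide by $N^d$. By (H1)–(H3), Step 1 and (3),

$$N^{-d}\sum_xf_N(x)\eta_{Nt}(x)\longrightarrow\int f\rho_0\,dx+\int(v\cdot\nabla f)\,U(\cdot,t)\,dx=\int f\rho(\cdot,t)\,dx$$

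in probability. The empirical measures are positive, so the convergence extends to all $f\in C_c(\mathbb R^d)$. ∎

## Appendix: Proof of Lemma 3.3

Give each particle a jump clock of rate one and a sleep clock of rate $\lambda$. When its jump clock rings, an active particle takes a step of law $p$. When its sleep clock rings, a lone particle falls asleep.

Pair the particles of the two systems that start in $\{|x|\le R\}$, and call them *good*. The two members of a good pair share their clocks and steps. All other particles are *bad*. Both members of a pair become bad as soon as they leave $\{|x|\le R\}$ or one is asleep while the other is active. Bad particles remain bad and use independent clocks. Thus the members of a good pair always have the same position and state.

Give weight $e^{-R}$ to each good particle and weight $e^{-|x|}$ to a bad particle at $x$. Let $\Psi_t$ be the total weight in the two systems. Initially,

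$$\Psi_0=\sum_x\big(\eta^1(x)+\eta^2(x)\big)e^{-\max(|x|,R)}.$$

A jump of a good pair does not increase $\Psi$. Indeed, it wakes any good pair at the arrival site in both systems, and leaving the box only decreases its weight. There are two other transitions to consider.

1. A bad particle jumps from $x$, which happens at rate at most one. It may wake one member of a good pair, creating two bad particles at the arrival site. The weight increases by at most $3e^re^{-|x|}$.

2. A good pair at $x$ falls asleep in only one system. This requires that it be the only good pair at $x$ and that a bad particle be present there. It happens at rate at most $\lambda$ at each such site, and increases the weight by at most $2e^{-|x|}$.

Hence $e^{-c_0t}\Psi_t$ is a nonnegative supermartingale. The two systems agree on $\{|x|\le R'\}$ until a bad particle is present in that set, and at that time $\Psi\ge e^{-R'}$. The maximal inequality bounds the probability that this occurs by time $t$ by $e^{c_0t+R'}\Psi_0$. ∎
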